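\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CP}{\mathbb{CP}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Ham}{\operatorname{Ham}}

\begin{document}

\begin{abstract}
Let $X\subset\CP^3\times\CP^3$ be the Fano fourfold cut out by two diagonal forms of bidegree $(1,1)$, with its monotone symplectic form. A three-torus acts on $X$ with twelve fixed points, so $X$ carries Hamiltonian pseudo-rotations. We compute over the integers the disc potentials of an interval of disjoint Lagrangian tori in $X$, and deduce that these tori are heavy over every field, with no bulk deformation. We also show that a closed monotone manifold with more disjoint heavy sets than its total Betti number has arbitrarily long finite bars. It follows that the boundary depth is unbounded on $\Ham(X)$ in every characteristic. This settles the question, raised by Kawamoto and Shelukhin, of whether pseudo-rotations and unbounded boundary depth can coexist. Products give examples in every even dimension at least eight.
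\end{abstract}

\title{Unbounded Boundary Depth in the Presence of Hamiltonian Pseudo-Rotations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

Let $(M,\omega)$ be a closed monotone symplectic manifold and $\F$ a field. For a Morse function on $M$, the critical points in excess of the Betti numbers cancel in pairs in the Morse complex, and each pair spans an interval of values. Floer theory attaches such intervals, the \textit{finite bars}, to any Hamiltonian diffeomorphism $\phi$. The length of the longest one is the \textit{boundary depth} $\beta(\phi;\F)$. A \textit{pseudo-rotation} has no more periodic points than the Betti numbers require, so none of its iterates has a finite bar. We ask whether the existence of one pseudo-rotation forces $\beta$ to be bounded on all of $\Ham(M)$.

In \cite{Ush}, Usher showed that $\beta$ is unbounded on many manifolds, including all products with a surface of positive genus. In the other direction, Shelukhin \cite{She} proved that $\beta$ is bounded when the even quantum homology is semisimple. That bound is one of the two halves of his proof of the Hofer--Zehnder conjecture for such manifolds. The extensions by Atallah--Lou \cite{AL} and Bai--Xu \cite{BX} rest on bounds of the same kind, the latter after a bulk deformation. Pseudo-rotations are known to force an abundance of holomorphic spheres (see Bai--Shelukhin--Wilkins--Xu \cite{BSWX}), so one might expect them to force such a bound as well. Kawamoto and Shelukhin pointed out in \cite[\S1.5]{KS} that they knew of no manifold admitting both pseudo-rotations and Hamiltonian diffeomorphisms of arbitrarily large boundary depth. They noted that examples exist if Morse--Bott pseudo-rotations are allowed. We construct a manifold with unbounded boundary depth and strongly non-degenerate pseudo-rotations.

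The example is explicit. Writing $p_i=a_ib_i$, it is
\[
X:=\{([a],[b])\in\CP^3\times\CP^3:\ p_1+p_2=2(p_4-p_3),\ \ p_3+p_4=2(p_2-p_1)\},
\]
with the restriction of the product Fubini--Study form. It has a Hamiltonian action of a $3$-torus with twelve fixed points, and generic elements of this torus are pseudo-rotations (cf. Proposition \ref{PRProp}). Denote by $\beta_k$ the length of the $k$-th longest finite bar. For every $k\geq1$ we find a torus-invariant function $H:X\to[0,1]$ whose flow satisfies (cf. Theorem \ref{MainThm})
\[
\lambda-\tfrac52\ \leq\ \beta_k(\phi_H^\lambda;\F)\ \leq\ \lambda
\]
for all $\lambda>0$ and all fields $\F$. The same estimate holds on $X\times\CP^j$ for every $j$.

The proof rests on a family of pairwise disjoint Lagrangian tori $L_r\subset X$. We count the Maslov index $2$ discs on $L_r$ over $\Z$ and obtain a potential of the form (cf. Theorem \ref{PotentialThm})
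\[
\pm T^{\frac12+I(r)}\,x\,(1+z_1)(1+z_2)\ \pm\ T^{\frac12-I(r)}\,x'\,(1+z_3)(1+z_4),\qquad z_1z_2z_3z_4=1,
\]
where $x,x'$ are monomials. Each summand vanishes to second order where all $z_i=-1$. So the areas $\frac12\pm I(r)$ do not need to balance, and there is a critical point with integer coordinates for every $r$. As a result, all $L_r$ with $r$ close to $1$ are heavy over every field (cf. Theorem \ref{HeavyThm}). Potentials with non-isolated critical points also occur on del Pezzo surfaces of low degree \cite{PT}. The point of $X$ is that they occur together with a torus action whose fixed points are isolated.

The second ingredient is general. If $M$ contains $m$ disjoint heavy sets over $\F$, then some autonomous flow has at least $m-\dim H_*(M;\F)$ finite bars whose lengths grow linearly (cf. Theorem \ref{BarsThm}). It matters that there are many heavy sets, and that they are heavy for one and the same Floer theory over a field. For instance, $S^2\times S^2$ has bounded boundary depth over $\C$ although it contains two disjoint heavy sets \cite{ElP}. The continuum of tori in $S^2\times S^2$ found by Fukaya--Oh--Ohta--Ono \cite{FOOO2} uses a different bulk deformation for each torus. The continua of heavy hypersurfaces found by Jo--Kang \cite{JK} use integer coefficients in an essential way, and they occur in $\CP^n$, where $\beta$ is bounded over every field.

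\begin{remark}
Our result shows that the Hofer--Zehnder conjecture for $X$ cannot be derived from a uniform bound on the undeformed boundary depth. We make no claim about the conjecture itself on $X$. We also leave open whether there are examples of dimension four or six.
\end{remark}

\subsection{Organization}
In \textbf{Section 2}, we fix our conventions and introduce the manifold $X$ and the tori $L_r$. In \textbf{Section 3}, we classify the holomorphic discs of Maslov index at most $2$ on $L_r$ and determine their signs. In \textbf{Section 4}, we use a closed-open map to prove that the tori are heavy.

In \textbf{Section 5}, which applies to any closed monotone manifold, we produce long bars from disjoint heavy sets. \textbf{Section 6} contains the main theorem, its consequences and the higher-dimensional examples.

\section{Preliminary Constructions}

\subsection{Filtered Floer Complexes}\label{FloerSec}
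Let $(M^{2n},\omega)$ be closed and connected, with $\omega=\tau c_1$ on $\pi_2(M)$ for some $\tau>0$. Fix a field $\F$ and put $B:=\dim_\F H_*(M;\F)$.

For a non-degenerate $H:S^1\times M\to\R$, the complex $CF_*(H)$ is spanned over $\F$ by capped contractible $1$-periodic orbits $\bar x=(x,v)$. Two cappings are identified when they have the same area. The action is
\[
\A_H(x,v):=\int_0^1H_t(x(t))\,dt-\int v^*\omega,
\]
and signs are chosen so that Floer trajectories decrease it. A critical point of a $C^2$-small Morse function, with the constant capping, has degree equal to its Morse index. Recapping by $A\in\pi_2(M)$ changes the degree by $-2c_1(A)$ and the action by $-\omega(A)$. In particular, each $CF_k(H)$ is finite-dimensional. We write $CF^{\leq a}(H)$ for the subcomplex spanned by generators of action at most $a$, and $CF^{>a}(H)$ for the quotient by it. We use the following standard facts.

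\begin{enumerate}
\item The PSS isomorphism identifies $HF_*(H)$ with quantum homology \cite{MS}. Hence $\dim_\F HF_k(H)\leq B$ for every $k$, and there is a fundamental class $[M]\in HF_{2n}(H)$.
\item As a filtered complex, $CF_*(H)$ is a direct sum of single generators and of pairs $y,z$ with $\partial z=y$ \cite{Bar}, \cite{UZ}. A pair is a \textit{finite bar} of degree $|y|$ and length $\A_H(z)-\A_H(y)$. Up to recapping there are finitely many finite bars. If their number is $N$, then $H$ has $B+2N$ contractible $1$-periodic orbits.
\item Let $\beta_1\geq\beta_2\geq\dots$ be the lengths of these bars, followed by zeros. Each $\beta_k$ depends only on the time-one map and is $1$-Lipschitz for the Hofer metric \cite{Ush}, \cite{UZ}, \cite{KiS}. It therefore extends to $\Ham(M)$, and it vanishes at the identity. The boundary depth is $\beta:=\beta_1$.
\item The spectral invariant $c(H)$ is the infimum of all $a$ such that $[M]$ comes from $H_{2n}(CF^{\leq a}(H))$. It is continuous in the $C^0$-norm of $H$.
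\end{enumerate}

\begin{defn}[Heavy Set]\label{HeavyDefn}
A compact set $K\subset M$ is heavy over $\F$ if $c(H)\geq\int_0^1\min_KH_t\,dt$ for every non-degenerate $H$.
\end{defn}

After homogenization, this inequality gives heaviness in the sense of Entov--Polterovich \cite{EP}.

\begin{defn}[Pseudo-Rotation]\label{PRDefn}
A Hamiltonian diffeomorphism is a strongly non-degenerate pseudo-rotation if all of its iterates are non-degenerate and have exactly $\dim_\F H_*(M;\F)$ fixed points, for every field $\F$.
\end{defn}

\subsection{The Fourfold}
Consider the four pairwise independent linear forms on $\C^2$
\[
\ell_1=\xi_1-\tfrac12\xi_0,\qquad\ell_2=\xi_1+\tfrac12\xi_0,\qquad\ell_3=\xi_0-\tfrac12\xi_1,\qquad\ell_4=\xi_0+\tfrac12\xi_1.
\]
The two equations defining $X$ say that there is a unique $\xi=(\xi_0,\xi_1)$ with
\begin{equation}\label{XEq}
a_ib_i=\ell_i(\xi)\qquad(i=1,\dots,4).
\end{equation}
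Explicitly, $\xi_0=p_2-p_1$ and $\xi_1=p_4-p_3$, so these are sections of $\mathcal O(1,1)$. Let $D_j$ be the divisor of $\xi_j$, and put $D:=D_0+D_1$ and $w:=\xi_1/\xi_0$.

We normalize $d^c$ by $dd^c=\frac{i}{2\pi}\partial\bar\partial$, and equip $X$ with the K\"ahler form $\omega:=dd^c\log(|a|^2|b|^2)$. Its complex structure is denoted by $J_0$. The torus $\TT:=(S^1)^4/S^1$, where $S^1$ is the diagonal, acts on $X$ by
\[
a_i\mapsto s_ia_i,\qquad b_i\mapsto s_i^{-1}b_i.
\]
This action is Hamiltonian and preserves $w$. It extends to the complexification $\TT_\C$.

\begin{prop}\label{PRProp}
The variety $X$ is smooth, connected and simply connected, of real dimension $8$, and $c_1(X)=[D]=2[\omega]$. The action of $\TT$ has exactly twelve fixed points, and $\dim_\F H_*(X;\F)=12$ for every field $\F$. Any element that generates a dense subgroup of $\TT$ is a strongly non-degenerate pseudo-rotation.
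\end{prop}

\begin{proof}
A non-trivial linear combination of the two equations has the form $\sum c_ia_ib_i$ with $\sum c_i\ell_i=0$, so at least three of the $c_i$ are non-zero. If its differential vanishes at a point of $X$, then $a_i=b_i=0$ for three indices. By \eqref{XEq} we get $\xi=0$, so $a_jb_j=0$ for the remaining index $j$. Then $a=0$ or $b=0$, which is impossible. Thus $X$ is a smooth complete intersection. The Lefschetz theorem and adjunction give the first statement.

The fixed points of $\TT$ in $\CP^3\times\CP^3$ are the pairs consisting of the $i$-th and $j$-th coordinate points. By \eqref{XEq}, such a pair lies in $X$ exactly when $i\neq j$. A generic component of the moment map is therefore a Morse function with twelve critical points, all of even index. This computes the homology.

If $g$ generates a dense subgroup of $\TT$, then so does each $g^k$ with $k\geq1$. The fixed points of $g^k$ are thus those of $\TT$. They are non-degenerate, because the weights at an isolated fixed point are non-trivial characters.
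\end{proof}

\begin{lemma}\label{FreeLemma}
The group $\TT_\C$ acts freely at every point of $X$ where $\xi\neq0$ and $(a_i,b_i)\neq(0,0)$ for all $i$.
\end{lemma}

\begin{proof}
Suppose that $s_ia_i=\alpha a_i$ and $s_i^{-1}b_i=\alpha'b_i$ for all $i$. Some product $a_jb_j$ is non-zero, so $\alpha\alpha'=1$. It follows that $s_i=\alpha$ for every $i$.
\end{proof}

\subsection{A Family of Lagrangian Tori}

\begin{defn}
For $\frac12<r<2$, we set
\[
L_r:=\Big\{([a],[b])\in X:\ \frac{|a_i|}{|a|}=\frac{|b_i|}{|b|}\text{ for all }i,\quad|\xi_1|=r|\xi_0|\Big\}.
\]
\end{defn}

On $L_r$ some $a_ib_i$ is non-zero, so both $\xi_0$ and $\xi_1$ are non-zero. Normalize $\xi_0=1$ and $|a|=|b|$. Then
\[
|w|=r,\qquad|a_i|^2=|\ell_i(1,w)|\neq0,\qquad b_i=\ell_i(1,w)/a_i.
\]
Hence $w$ and the arguments of the $a_i$ identify $L_r$ with $S^1\times\TT$. The tori $L_r$ are pairwise disjoint and do not meet $D$.

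Let $e_i\in H_1(L_r;\Z)$ be the class of an orbit of the $i$-th circle factor. The $e_i$ span $H_1(\TT;\Z)$, subject only to the relation
\begin{equation}\label{RelationEq}
e_1+e_2+e_3+e_4=0.
\end{equation}
Together with any loop along which $w$ winds once, they generate $H_1(L_r;\Z)$. We write $\deg_w$ for the winding number of $w$.

\begin{lemma}\label{AreaLemma}
Each $L_r$ is Lagrangian. There is a function $I(r)$ with $I(1)=0$ such that, for all $A\in H_2(X,L_r)$,
\begin{equation}\label{AreaEq}
\omega(A)=\tfrac12A\cdot D+I(r)\deg_w(\partial A).
\end{equation}
\end{lemma}

\begin{proof}
The function $\psi:=\log\big(|a|^2|b|^2/|\xi_0\xi_1|\big)$ is well defined on $X\setminus D$, and $dd^c\psi=\omega-\frac12[D]$ as currents. Put
\[
S(w):=\sum_i|\ell_i(1,w)|,\qquad\psi_0(w):=\log\frac{S(w)^2}{|w|}.
\]
The function $\psi_0$ is smooth for $\frac12<|w|<2$. By Cauchy--Schwarz, $|a||b|\geq\sum|a_ib_i|=|\xi_0|S(w)$, with equality on $L_r$. So $\psi-\psi_0\circ w$ is non-negative and vanishes on $L_r$, and therefore its differential vanishes at each point of $L_r$. Since $w$ is holomorphic, $d^c\psi=w^*d^c\psi_0$ at these points.

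The restriction of $d^c\psi$ to $L_r$ is thus pulled back from a circle. It is closed, so $L_r$ is Lagrangian. Stokes' theorem gives \eqref{AreaEq} with $I(r):=\int_{|w|=r}d^c\psi_0$.

Finally, $S(1/\bar w)=S(w)/|w|$, so $\psi_0(1/\bar w)=\psi_0(w)$. The radial derivative of $\psi_0$ vanishes on the unit circle, and hence $I(1)=0$.
\end{proof}

\section{The Disc Potential over $\Z$}

Let $V_1,V_2,V_3$ be the vector fields generated by a basis of the Lie algebra of $\TT$. Let $Y$ be a $\TT$-invariant vector field on $L_r$ with $dw(Y)=iw$. We give $L_r$ the orientation and the spin structure defined by the frame $(V_1,V_2,V_3,Y)$.

For a class $A$ of Maslov index $\mu(A)=2$, let $n_A\in\Z$ be the degree of the evaluation map on the space of $J_0$-holomorphic discs in class $A$ with one boundary marked point. The \textit{disc potential} is
\[
W_r:=\sum_{\mu(A)=2}n_AT^{\omega(A)}z^{\partial A},
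\]
where $z^\gamma$ denotes $\gamma\in H_1(L_r;\Z)$ as an element of the group ring. This section is devoted to the following computation.

\begin{theorem}\label{PotentialThm}
Let $\frac12<r<2$. Then $\mu(A)=2A\cdot D$ for all $A\in H_2(X,L_r)$. Every non-constant $J_0$-holomorphic disc on $L_r$ has Maslov index at least $2$, and those of index $2$ are regular. Moreover, there are classes $\gamma,\gamma'\in H_1(L_r;\Z)$ such that
\[
W_r=\pm T^{\frac12+I(r)}z^{\gamma}(1+z^{e_1})(1+z^{e_2})\pm T^{\frac12-I(r)}z^{\gamma'}(1+z^{e_3})(1+z^{e_4}).
\]
\end{theorem}

We follow the method of Auroux \cite{Aur} for conic fibrations. Factors of the form $(1+z_1)(1+z_2)$ are familiar from the conifold and related local models \cite{CPU}, \cite{AAK}.

\subsection{Construction of the Discs}
Let $\zeta$ be the coordinate on the closed unit disc $\DD$, and put $w=r\zeta$. The functions $\ell_3(1,r\zeta)$ and $\ell_4(1,r\zeta)$ have no zeros on $\DD$, and we choose holomorphic square roots $g_3,g_4$ of them. For $i=1,2$, the function $\ell_i(1,r\zeta)$ has one simple zero, at $\zeta_1=\frac1{2r}$ and $\zeta_2=-\frac1{2r}$ respectively. We factor it as
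\[
\ell_i(1,r\zeta)=B_ig_i^2,\qquad B_i:=\frac{\zeta-\zeta_i}{1-\zeta_i\zeta},\qquad g_i:=\sqrt{r(1-\zeta_i\zeta)}.
\]
None of the $g_i$ vanishes on $\DD$, and $|B_i|=1$ on $\partial\DD$.

\begin{defn}
For $\sigma=(\sigma_1,\sigma_2)\in\{0,1\}^2$, the disc $u_\sigma:(\DD,\partial\DD)\to(X,L_r)$ is given by
\[
(a_i,b_i)=(B_i^{\sigma_i}g_i,\ B_i^{1-\sigma_i}g_i)\quad(i=1,2),\qquad(a_i,b_i)=(g_i,g_i)\quad(i=3,4).
\]
\end{defn}

These discs satisfy \eqref{XEq} with $\xi=(1,r\zeta)$, so $u_\sigma\cdot D_0=0$ and $u_\sigma\cdot D_1=1$. On the boundary, $u_\sigma$ is obtained from $u_{(0,0)}$ by acting with the loop $(B_1^{\sigma_1},B_2^{\sigma_2},1,1)$ in $\TT$. Writing $\gamma:=[\partial u_{(0,0)}]$, we get
\begin{equation}\label{BoundaryEq}
[\partial u_\sigma]=\gamma+\sigma_1e_1+\sigma_2e_2.
\end{equation}

Exchanging the indices $1\leftrightarrow3$ and $2\leftrightarrow4$ in both $a$ and $b$ defines a holomorphic isometry $\iota$ of $X$. It exchanges $\xi_0$ and $\xi_1$, and it maps $L_{1/r}$ to $L_r$. Applying $\iota$ to the four discs on $L_{1/r}$ gives four more discs $u'_\sigma$ on $L_r$. They satisfy $u'_\sigma\cdot D_0=1$, $u'_\sigma\cdot D_1=0$ and
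\begin{equation}\label{BoundaryEqII}
[\partial u'_\sigma]=\gamma'+\sigma_1e_3+\sigma_2e_4,
\end{equation}
where $\gamma':=[\partial u'_{(0,0)}]$. The eight boundary classes are distinct.

\begin{lemma}\label{SplitLemma}
For each of these eight discs $u$, the sections $V_1,V_2,V_3$ and the differential $du$ define an isomorphism of holomorphic bundle pairs
\[
(\C^3,\R^3)\oplus(T\DD,T\partial\DD)\cong(u^*TX,u^*TL_r).
\]
In particular, $u$ is regular and has Maslov index $2$.
\end{lemma}

\begin{proof}
By symmetry we may take $u=u_\sigma$. Lemma \ref{FreeLemma} applies at every point of $u$, so the holomorphic sections $V_1,V_2,V_3$ are linearly independent over $\C$ along $u$. They lie in the kernel of $dw$, whereas $d(w\circ u)=r\,d\zeta$ is nowhere zero. This gives the isomorphism of bundles. On $\partial\DD$, the $V_j$ and the tangent to $\partial u$ lie in $TL_r$, so they span it.
\end{proof}

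\begin{lemma}\label{ClassLemma}
A $J_0$-holomorphic disc $u$ on $L_r$ with $u\cdot D=0$ is constant. If $u\cdot D=1$, then up to reparametrization $u$ is a $\TT$-translate of one of the eight discs above.
\end{lemma}

\begin{proof}
The numbers $u\cdot D_0$ and $u\cdot D_1$ are non-negative, so in both cases one of them is zero. Using $\iota$, we may assume that $u$ avoids $D_0$. Lift $u$ to holomorphic functions $(a,b)$ on $\DD$ with $\xi_0\equiv1$. Choose a nowhere vanishing holomorphic function $h$ with $|h|^2=|b|/|a|$ on $\partial\DD$, and replace $(a,b)$ by $(ha,h^{-1}b)$. Then $|a_i|=|b_i|$ on $\partial\DD$ for every $i$.

Each quotient $f_i:=a_i/b_i$ is meromorphic and has modulus one on $\partial\DD$. Its zeros and poles are zeros of $\ell_i(1,w)$, and $a_i^2=f_i\,\ell_i(1,w)$. The function $w\circ u$ is holomorphic, has modulus $r$ on $\partial\DD$, and has $u\cdot D$ zeros.

If it has no zeros, it is constant. Then so are all $f_i$ and all $a_i$, and $u$ is constant.

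If it has one zero, we reparametrize so that $w\circ u=r\zeta$. Then $f_3$ and $f_4$ are constants of modulus one. For $i=1,2$, exactly one of $a_i,b_i$ vanishes at $\zeta_i$, and it does so simply. Hence $f_i$ is $B_i$ or $B_i^{-1}$ times a constant of modulus one. These choices determine $\sigma$, and they determine each $a_i$ up to a constant of modulus one. So $u$ is a $\TT$-translate of $u_\sigma$.
\end{proof}

\subsection{Orientations}

\begin{lemma}\label{SignLemma}
The four numbers $n_{[u_\sigma]}$ are all equal to $1$ or all equal to $-1$. The same holds for the four numbers $n_{[u'_\sigma]}$.
\end{lemma}

\begin{proof}
By Lemma \ref{ClassLemma}, the space of discs in class $[u_\sigma]$ with one boundary marked point is $\TT\times\partial\DD$. The evaluation map $(s,\zeta)\mapsto s\cdot u_\sigma(\zeta)$ is a diffeomorphism onto $L_r$, so its degree is $\pm1$.

The orientation of the moduli space at a disc $u$ is determined by the bundle pair $(u^*TX,u^*TL_r)$, together with the homotopy class of the boundary trivialization given by the spin structure (see \cite[Chapter 8]{FOOO1} and \cite{Cho}). Write $\zeta=e^{i\theta}$ on $\partial\DD$. Since $w\circ u_\sigma=r\zeta$, the difference $\partial_\theta u_\sigma-Y$ lies in the span of the $V_j$. Hence the frame $(V_1,V_2,V_3,Y)$ along $\partial u_\sigma$ is homotopic to $(V_1,V_2,V_3,\partial_\theta u_\sigma)$.

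So Lemma \ref{SplitLemma} identifies the four framed bundle pairs with one and the same model. In this model, the infinitesimal reparametrizations are the holomorphic sections of the second summand, and the differential of the evaluation map is evaluation of sections at a boundary point. Neither depends on $\sigma$, so neither does the degree. For the discs $u'_\sigma$, the same argument applies with $-Y$ in place of $Y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{PotentialThm}]
The homomorphisms $\mu$ and $A\mapsto2A\cdot D$ agree on the image of $H_2(X)$, because $c_1(X)=[D]$. They agree on the eight discs by Lemma \ref{SplitLemma}. By \eqref{BoundaryEq} and \eqref{BoundaryEqII}, the boundaries of these discs generate $H_1(L_r;\Z)$. Hence the two homomorphisms agree on $H_2(X,L_r)$.

Lemmas \ref{SplitLemma} and \ref{ClassLemma} now give the statements on Maslov indices and regularity. By \eqref{AreaEq}, each $u_\sigma$ has area $\frac12+I(r)$ and each $u'_\sigma$ has area $\frac12-I(r)$. The formula for $W_r$ follows from \eqref{BoundaryEq}, \eqref{BoundaryEqII} and Lemma \ref{SignLemma}.
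\end{proof}

\begin{cor}\label{CritCor}
The torus $L_1$ is monotone. For every $r$, there is a homomorphism $\rho:H_1(L_r;\Z)\to\{\pm1\}$ such that
\[
\Theta:=\sum_{\mu(A)=2}n_A\,\rho(\partial A)\,T^{\omega(A)}\,\partial A=0\quad\text{in }H_1(L_r;\Z)\otimes\Z[T^\R].
\]
\end{cor}

\begin{proof}
On $H_2(X,L_1)$ we have $\omega=\mu/4$, by \eqref{AreaEq} and Theorem \ref{PotentialThm}. The relation \eqref{RelationEq} has an even number of terms, so we may define $\rho(e_i)=-1$ for all $i$ and $\rho(\gamma)=1$. Then
\[
\sum_\sigma(-1)^{\sigma_1+\sigma_2}(\gamma+\sigma_1e_1+\sigma_2e_2)=0.
\]
Thus the contributions of the $u_\sigma$ cancel among themselves. The same is true of the $u'_\sigma$.
\end{proof}

\section{Closed-Open Map}

We now convert Corollary \ref{CritCor} into an estimate for spectral invariants.

\begin{theorem}\label{HeavyThm}
There exists $\delta>0$ such that, whenever $|r-1|<\delta$, the torus $L_r$ is heavy over every field $\F$.
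\end{theorem}

For monotone Lagrangians, estimates of this kind go back to Albers \cite{Alb} and Biran--Cornea \cite{BC1}. For general Lagrangians in characteristic zero, see \cite{FOOO3}. To treat the non-monotone tori $L_r$ in all characteristics, we reduce to the monotone theory by Fukaya's trick \cite{Fuk}.

\subsection{Geometric Preliminaries}
Choose a smooth family of diffeomorphisms $f_r$ of $X$ with $f_1=\mathrm{id}$ and $f_r(L_1)=L_r$. Put $\Omega_r:=(f_r)_*\omega$. By Corollary \ref{CritCor}, $L_r$ is a monotone Lagrangian for $\Omega_r$, with minimal Maslov number $2$. Choose $\delta$ so that $\Omega_r$ tames $J_0$ for $|r-1|<\delta$. Fix such an $r$ and write $L:=L_r$.

Let $\mathcal U$ be the path component of $J_0$ in the open set of almost complex structures tamed by both $\omega$ and $\Omega_r$. All almost complex structures in this section are taken from $\mathcal U$. For $J\in\mathcal U$, every non-constant $J$-holomorphic disc on $L$ has Maslov index at least $2$ and positive $\omega$-area. The numbers $n_A$ do not depend on the choice of a regular $J\in\mathcal U$, so they are given by Theorem \ref{PotentialThm}.

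Let
\[
\Lambda:=\Big\{\sum_ic_iT^{\alpha_i}:c_i\in\F,\ \alpha_i\in\R,\ \alpha_i\to+\infty\Big\},
\]
and let $q$ be a variable of degree $-2$. Choose a perfect Morse function on $L$ and a generic $J\in\mathcal U$. We consider the pearl complex of Biran--Cornea \cite{BC1}, \cite[\S2]{BC2} for the monotone Lagrangian $L\subset(X,\Omega_r)$,
\[
\mathcal C:=H_*(L;\F)\otimes_\F\Lambda[q,q^{-1}].
\]
We twist its coefficients so that a trajectory of total class $A$ has weight
\begin{equation}\label{WeightEq}
\rho(\partial A)\,T^{\omega(A)}\,q^{\mu(A)/2}.
\end{equation}
The area here is measured with $\omega$, not with $\Omega_r$. The weight is multiplicative in $A$, which is all that twisting requires. The maximum of the Morse function represents the unit $[L]$.

\begin{lemma}[cf. \cite{Buh}, \cite{BC2}]\label{WideLemma}
The differential $d$ of $\mathcal C$ is zero.
\end{lemma}

\begin{proof}
We have $d=\sum_{j\geq1}d_jq^j$, where $d_j$ raises the Morse degree by $2j-1$. So $d$ vanishes on $H_4(L)$. For $y\in H_3(L)$ only $d_1$ contributes, and $d_1y=\pm(y\cdot\Theta)[L]$. This is zero by Corollary \ref{CritCor}.

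The quantum product on $\mathcal C$ satisfies the Leibniz rule, and its $q^0$-term is the intersection product. Since $L$ is a torus, a class in $H_k(L)$ with $k<3$ is a sum of intersection products of classes in $H_3(L)$ with classes in $H_{k+1}(L)$. It differs from the corresponding sum of quantum products by terms of Morse degree greater than $k$. The claim follows by descending induction on $k$.
\end{proof}

\begin{lemma}\label{COLemma}
Let $H$ be a non-degenerate Hamiltonian on $(X,\omega)$ with no $1$-periodic orbit contained in $L$. Let $H^0\leq H$ be a Hamiltonian which equals a function $m(t)$ of time alone near $L$. Then there is an $\F$-linear chain map $\Phi:CF_*(H)\to\mathcal C_{*-4}$ with the following properties.
\begin{enumerate}
\item $\Phi_*[X]=[L]$.
\item If the power $T^\alpha$ occurs in $\Phi(\bar x)$, then $\A_H(\bar x)\geq\int_0^1m(t)\,dt-\alpha$.
\end{enumerate}
\end{lemma}

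\begin{proof}
For $s\leq0$, let $H_s$ be a non-increasing homotopy equal to $H$ for $s\ll0$ and to $H^0$ near $s=0$. Choose a generic family $J_{s,t}\in\mathcal U$ which agrees with the family defining $CF(H)$ for $s\ll0$ and with $J$ near $s=0$. Given $\bar x=(x,v)$, consider the solutions $u:(-\infty,0]\times S^1\to X$ of Floer's equation for $(H_s,J_{s,t})$ with
\[
\lim_{s\to-\infty}u(s,\cdot)=x,\qquad u(0,\cdot)\subset L.
\]
The coefficient of a critical point $y$ in $\Phi(\bar x)$ counts rigid pairs consisting of such a $u$ and a pearly trajectory from $u(0,0)$ to $y$. Each pair has the weight \eqref{WeightEq}, where $A$ is the sum of $[v\#u]$ and the classes of the discs in the trajectory.

The energy identity and $\partial_sH_s\leq0$ give
\begin{equation}\label{EnergyEq}
0\leq E(u)\leq\A_H(\bar x)-\int_0^1m(t)\,dt+\omega(v\#u).
\end{equation}
The discs in the trajectory have non-negative $\omega$-area, so $\omega(v\#u)\leq\omega(A)$. This proves item (2). The estimate \eqref{EnergyEq} also bounds the energy in terms of $\omega(A)$. By Gromov compactness, only finitely many classes $A$ contribute below any given area, so the sum defining $\Phi$ converges in $\Lambda$.

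The remaining claims are proved as for the Floer model of the module structure in \cite{BC1}, with signs as in \cite[Appendix A]{BC2}. Apart from the convergence just discussed, those arguments use monotonicity only through the positivity of the Maslov indices of unperturbed holomorphic discs and spheres. This positivity holds for all structures in $\mathcal U$. We recall the steps.

The half-cylinders are regular for generic $J_{s,t}$, since none of them is independent of $s$. In moduli spaces of dimension at most one, non-simple strings of discs do not occur. Indeed, replacing such a string by a simple one lowers the total Maslov index by at least $2$. Sphere bubbles, and disc bubbles that can be discarded without breaking the string, are excluded for the same reason.

The ends of a one-dimensional moduli space are therefore of three kinds: a Floer cylinder breaks off, a Morse flow segment breaks, or two consecutive components meet at a boundary node. Each end of the third kind occurs twice, once through bubbling and once through a flow segment shrinking to a point, and the two occurrences cancel. The other two kinds give the chain map equation.

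Finally, glue the PSS planes representing $[X]$ to the half-cylinders and deform the Hamiltonian term to zero. The same analysis shows that $\Phi_*[X]$ is computed by $J$-holomorphic discs with an unconstrained interior marked point, followed by a pearly trajectory. This is the action of $[X]$ on $[L]$ in the module structure of \cite{BC1}, and $[X]$ acts as the identity. This proves item (1).
\end{proof}

\subsection{Proof of Theorem \ref{HeavyThm}}
By continuity of $c$, we may assume that no $1$-periodic orbit of $H$ lies in $L$. Given $\epsilon>0$, choose a smooth function $m(t)$ with
\[
\min_LH_t-\epsilon<m(t)<\min_LH_t.
\]
Let $\chi$ be a cut-off function equal to $1$ near $L$ and supported where $H_t>m(t)$ for all $t$. Then $H^0:=\chi m+(1-\chi)H$ satisfies the assumptions of Lemma \ref{COLemma}.

Let $z\in CF_8(H)$ be any cycle representing $[X]$. By Lemma \ref{WideLemma} and item (1) of Lemma \ref{COLemma}, we have $\Phi(z)=[L]$ at the chain level. So $T^0$ occurs in $\Phi(\bar x)$ for some generator $\bar x$ appearing in $z$. By item (2), $\A_H(\bar x)\geq\int_0^1m(t)\,dt$. Since $z$ was arbitrary,
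\[
c(H)\geq\int_0^1\min_LH_t\,dt-\epsilon.
\]
Letting $\epsilon\to0$ finishes the proof.\qed

\section{Long Bars from Disjoint Heavy Sets}

In this section $(M^{2n},\omega)$, $\tau$, $\F$ and $B$ are as in Section \ref{FloerSec}.

\begin{theorem}\label{BarsThm}
Let $m>B$, and let $K_1,\dots,K_m\subset M$ be heavy over $\F$. Let $h_1,\dots,h_m:M\to[0,1]$ be smooth functions with pairwise disjoint supports and $h_i\equiv1$ on $K_i$. Put $H:=\sum_ih_i$. Then, for all $\lambda>0$,
\[
\beta_{m-B}(\phi_H^\lambda;\F)\geq\lambda-\tau(n+1).
\]
\end{theorem}

The idea is that the Floer complex of a sum of Hamiltonians with disjoint supports splits at high action. This is a form of Varolgunes's Mayer--Vietoris property \cite{Var}, whose relation to heavy sets is studied in \cite{MSV}. In the monotone case the splitting has a direct proof, which works over any field.

\subsection{Algebraic Preliminaries}

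\begin{lemma}\label{RankLemma}
Let $G$ be a non-degenerate Hamiltonian and let $a<b$. Suppose that the map
\[
H_k(CF^{>a}(G))\to H_k(CF^{>b}(G))
\]
has rank at least $m$. Then $G$ has at least $m-B$ finite bars of degree $k-1$ and length greater than $b-a$.
\end{lemma}

\begin{proof}
The rank is additive over the decomposition in item (2) of Section \ref{FloerSec}. There are at most $B$ single generators of degree $k$, and each contributes at most $1$. A pair $\partial z=y$ contributes $1$ if $|z|=k$, $\A_G(y)\leq a$ and $\A_G(z)>b$. Otherwise it contributes $0$.
\end{proof}

\subsection{Geometric Realization}
Put $a:=\tau(n+1)$. We may assume that $\lambda>a$. Fix $\eta>0$ with $\eta<\tau/2$ and $\lambda-3\eta>a$.

Let $S_i$ be the support of $h_i$. Since $M$ is connected, the $S_i$ do not cover it. So there is a Morse function $f$ with all of its critical points outside $\bigcup S_i$. After scaling $f$ down, we may assume the following:
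\begin{enumerate}
\item $|f|\leq\eta$.
\item The $1$-periodic orbits of $f$ are its critical points. They are non-degenerate, and their degrees are their Morse indices.
\item No trajectory of $f$ joins two different sets $S_i$ in time at most $1$.
\end{enumerate}
For functions $\kappa_i:S^1\times M\to\R$ with $|\kappa_i|<\min(1,\eta/\lambda)$, we define
\[
H_i:=\lambda h_i(1+\kappa_i)\geq0,\qquad G_i:=f+H_i,\qquad G:=f+\sum_iH_i.
\]
An orbit is said to be of \textit{type} $i$ if it meets $S_i$.

\begin{lemma}\label{OrbitLemma}
The $1$-periodic orbits of $G_i$ are the critical points of $f$ and the orbits of $G$ of type $i$. Every $1$-periodic orbit of $G$ is either a critical point of $f$ or has exactly one type. Near an orbit of type $i$ we have $G=G_i$. For generic $\kappa_i$, the Hamiltonians $G$ and $G_i$ are non-degenerate.
\end{lemma}

\begin{proof}
Outside $\bigcup S_j$ all of these Hamiltonians equal $f$. By item (3), a $1$-periodic orbit of any of them meets at most one $S_j$. If it meets only $S_i$, then $G=G_i$ near it. An orbit of $G$ which meets no $S_j$, or an orbit of $G_i$ which misses $S_i$, is an orbit of $f$ and hence a critical point. This proves the first three statements.

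An orbit of type $i$ must enter $\{h_i>0\}$. Otherwise the non-negative function $H_i$ would vanish along it together with its differential, and the orbit would be a critical point of $f$ in $S_i$. Near a point of $\{h_i>0\}$, varying $\kappa_i$ produces arbitrary variations of $G_i$. The usual Sard--Smale argument therefore makes all orbits of type $i$ non-degenerate.
\end{proof}

Fix such a generic choice. Since $G\geq G_i$, the homotopy
\[
G_i+\chi(s)(G-G_i),
\]
with $\chi$ decreasing from $1$ to $0$, defines a filtration-preserving continuation map $\Psi_i:CF(G)\to CF(G_i)$.

\begin{prop}\label{SplitProp}
For every $b\geq a$, the map $\Psi:=(\Psi_1,\dots,\Psi_m)$ induces an isomorphism
\[
H_{2n}(CF^{>b}(G))\cong\bigoplus_{i=1}^mH_{2n}(CF^{>b}(G_i)).
\]
These isomorphisms commute with increasing $b$.
\end{prop}

\begin{proof}
Consider a critical point $x$ of $f$, capped by a sphere $A$ so that its degree is $k\leq2n+1$. Then $k=\operatorname{ind}(x)-2c_1(A)$, so its action is
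\[
f(x)-\omega(A)=f(x)+\tfrac\tau2\big(k-\operatorname{ind}(x)\big)\leq\eta+\tfrac\tau2(2n+1)<a.
\]
Thus the critical points of $f$ do not appear in the quotient complexes in degrees $k\leq2n+1$. By Lemma \ref{OrbitLemma}, in such a degree the spaces $CF_k^{>b}(G)$ and $\bigoplus_iCF_k^{>b}(G_i)$ have the same finite basis. It consists of the capped orbits of types $1,\dots,m$ with degree $k$ and action greater than $b$. On the right, an orbit of type $i$ is placed in the $i$-th summand.

A continuation trajectory $u$ from $\bar x$ to $\bar y$, counted by $\Psi_j$, satisfies
\[
\A_G(\bar x)-\A_{G_j}(\bar y)=\iint|\partial_su|^2-\iint\chi'(s)\,(G-G_j)(t,u)\ \geq0.
\]
Equality forces $\partial_su\equiv0$, and hence $\bar y=\bar x$. If $\bar x$ has type $i$, then the homotopy from $G$ to $G_i$ is independent of $s$ near $x$. So the constant cylinder over $x$ is a regular solution, and it is the only solution from $\bar x$ to itself. In the common basis we therefore have
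\[
\Psi(\bar x)=\pm\bar x+(\text{generators of strictly smaller action}).
\]
It follows that the chain map induced by $\Psi$ on the quotients is bijective in all degrees $k\leq2n+1$. Hence it is an isomorphism on $H_{2n}$. The last statement holds because the same map $\Psi$ is used for every $b$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{BarsThm}]
Put $b:=\lambda-3\eta$. On $K_i$ we have $G_i\geq\lambda-2\eta$, so heaviness gives $c(G_i)>b$. By the long exact sequence, $[M]$ has non-zero image in $H_{2n}(CF^{>b}(G_i))$. The map producing this image factors through $H_{2n}(CF^{>a}(G_i))$. Thus
\[
H_{2n}(CF^{>a}(G_i))\to H_{2n}(CF^{>b}(G_i))
\]
is non-zero for each $i$. By Proposition \ref{SplitProp}, the corresponding map for $G$ has rank at least $m$.

By Lemma \ref{RankLemma}, $G$ has at least $m-B$ finite bars of length greater than $b-a$. They all have degree $2n-1$, so no two of them are related by recapping. Hence $\beta_{m-B}(\phi_G^1;\F)\geq\lambda-3\eta-a$. Since $|G-\lambda H|\leq2\eta$, the Hofer distance from $\phi^1_G$ to $\phi_H^\lambda$ is at most $4\eta$. The theorem follows by letting $\eta\to0$.
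\end{proof}

\section{Applications}

\subsection{Boundary Depth and Pseudo-Rotations}

\begin{theorem}\label{MainThm}
The closed, simply connected, monotone symplectic $8$-manifold $X$ admits strongly non-degenerate pseudo-rotations. For every $k\geq1$, there is a smooth $\TT$-invariant function $H:X\to[0,1]$ such that
\[
\lambda-\tfrac52\leq\beta_k(\phi_H^\lambda;\F)\leq\lambda
\]
for all $\lambda>0$ and all fields $\F$. In particular, the boundary depth is unbounded on $\Ham(X)$ over every field.
\end{theorem}

\begin{proof}
The first statement is Proposition \ref{PRProp}. Put $m:=k+12$ and choose distinct numbers $r_1,\dots,r_m\in(1-\delta,1+\delta)$. The tori $L_{r_i}$ are disjoint and $\TT$-invariant. By Theorem \ref{HeavyThm}, they are heavy over every field.

Choose $\TT$-invariant functions $h_i:X\to[0,1]$ with disjoint supports and $h_i\equiv1$ on $L_{r_i}$, and let $H:=\sum h_i$. Theorem \ref{BarsThm} with $n=4$, $\tau=\frac12$ and $B=12$ gives the lower bound. The upper bound holds because the Hofer norm of $\phi_H^\lambda$ is at most $\lambda$.
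\end{proof}

\begin{cor}
For every $k\geq1$ and $R>0$, there is a Hofer ball of radius $R$ in $\Ham(X)$ on which $\beta_k>0$ over every field. Each non-degenerate element of this ball has at least $12+2k$ fixed points.
\end{cor}

\begin{proof}
Center the ball at $\phi_H^\lambda$ with $\lambda>R+\frac52$, and apply items (2) and (3) of Section \ref{FloerSec}.
\end{proof}

\begin{cor}
The quantum homology of $X$ is not semisimple over any ground field.
\end{cor}

\begin{proof}
The homology of $X$ is concentrated in even degrees. On a closed monotone manifold whose even quantum homology over $\F$ is semisimple, $\beta(\,\cdot\,;\F)$ is bounded \cite{She}. This would contradict Theorem \ref{MainThm}.
\end{proof}

\subsection{Examples}

\subsubsection{Higher Dimensions}
For $j\geq1$, give $X\times\CP^j$ the form $\omega\oplus\frac{j+1}{2}\omega_{FS}$, where a line has $\omega_{FS}$-area $1$. This manifold is monotone and has dimension $8+2j$. It carries a Hamiltonian torus action with isolated fixed points. By the argument of Proposition \ref{PRProp}, it admits strongly non-degenerate pseudo-rotations.

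Let $f$ be a small Morse function on $\CP^j$ with critical points of even index only. Its Floer differential is zero. Over a common Novikov field, the Floer complex of $G\oplus f$ is therefore a sum of $j+1$ shifted copies of that of $G$. Hence $\beta_k(\phi\times\mathrm{id};\F)\geq\beta_k(\phi;\F)$ for all $\phi\in\Ham(X)$ (cf. \cite{Ush}). So the estimates of Theorem \ref{MainThm} hold for $\phi_H^\lambda\times\mathrm{id}$, and there are examples in every even dimension at least $8$.

\subsubsection{The Monotone Torus $L_1$}
We end with an independent check of Theorem \ref{PotentialThm}, which is not used above. Along $\partial u_{(0,0)}$ the quotients $a_i/b_i$ have winding numbers $(-1,-1,0,0)$. Along $\partial u'_{(0,0)}$ they have winding numbers $(0,0,-1,-1)$. Since $w$ winds in opposite directions on the two loops, $\gamma+\gamma'=0$. Set $T=1$ and take both signs to be positive. Then the constant term of $W_1^{2d}$ is
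\[
\binom{2d}{d}\sum_{l=0}^d\binom dl^4=(2d)!\sum_{l+l'=d}\frac{(d!)^2}{(l!)^4(l'!)^4}.
\]
The right-hand side is the coefficient of the regularized quantum period given by Givental's formula \cite{Giv} for an intersection of two $(1,1)$-divisors in $\CP^3\times\CP^3$. This is the agreement predicted by Tonkonog's theorem \cite{Ton}.

\end{document}
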